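\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\ovl}{\overline}
\newcommand{\wdt}{\widetilde}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\kk}{\Bbbk}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Optimal \L ojasiewicz inequality]{The optimal \L ojasiewicz inequality for power series in two variables and the growth of Artin functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
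Rond proved a \L ojasiewicz inequality for polynomial equations over $\kk[[x,y]]$, with an exponent that is doubly exponential in the order of contact with the singular locus. In characteristic zero we obtain a singly exponential exponent, for arbitrary power series coefficients, and we show that this growth is optimal. The Artin function of an isolated singularity is therefore at most exponential, and it can be exponential. For general singularities the optimal bound is a tower of exponentials whose height is the depth of the singular stratification. In $n$ variables the optimal bounds are the iterates of the $n$-th Ackermann function.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field of characteristic zero and let $\m$ be the maximal ideal of $A_n:=\kk[[x_1,\dots,x_n]]$. We study how small a polynomial map has to be at a point in order to have a zero near that point, in the Krull topology. The starting point is the Strong Approximation Theorem:

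\begin{theorem}[\cite{Ar69}, \cite{PP}]
Let $f$ be a finite system of polynomials in $A_n[z]$, $z=(z_1,\dots,z_m)$. For every $c\in\N$ there is $\beta\in\N$ such that every $\ovl z\in A_n^m$ with $f(\ovl z)\in\m^{\beta}$ is congruent modulo $\m^c$ to a zero of $f$.
\end{theorem}

The least such $\beta$ is denoted by $\beta_f(c)$, and $\beta_f$ is the Artin function of $f$. For $n=1$ it has an affine bound by Greenberg's theorem \cite{Gr}, which amounts to a \L ojasiewicz inequality. Artin asked how it grows in general \cite{Ar70}, and Lascar showed that Artin's proof is effective \cite{La}. Affine bounds are known for special equations (see \cite{Hi} and the survey \cite{Ro18}), but for $n\geq2$ the Artin function of $z_1^2-z_2^2z_3$ is at least quadratic \cite{Ro05}. We know of no earlier example of superpolynomial growth.

For $n=2$ the best upper bound that we know of is the following one, which extends the binomial case treated in \cite{Ro10}. Here $H_f$ is Elkik's Jacobian ideal.

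\begin{theorem}[{Rond \cite[Theorem 4.3, Corollary 4.12]{Ro13}}]\label{rond}
There is a constant $K$ with the following property. Let $f$ be a system in $\kk[x,y,z]$ of degree at most $d$, where $d\geq 2$. If $\ovl z\in\kk[[x,y]]^m$ satisfies
$$\ord H_f(\ovl z)<s\quad\text{and}\quad \ord f(\ovl z)\geq d^{K^{ms}}(c+1),$$
then $\ovl z$ is congruent modulo $\m^c$ to a zero of $f$. If moreover $f(0)=0$ and $H_f$ contains a power of $(z)$, then $\beta_f$ has a doubly exponential bound.
\end{theorem}

Our main result replaces $d^{K^{ms}}$ by $C^{s}$ and allows arbitrary coefficients in $\kk[[x,y]]$ (Theorem \ref{main}). It gives a singly exponential bound for isolated singularities, and a tower of $h$ exponentials for a singular stratification of depth $h$ (Corollary \ref{tower}). Each of these growth rates is attained (Theorem \ref{sharp}). For instance, the Artin function of
$$(z_1^2+yz_2^2)(x^4z_1^4+yz_2^4)-y(z_3^2-xz_4^2)$$
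grows exponentially. Finally we answer Artin's question for every $n$, for equations with polynomial coefficients: the optimal bounds are the iterates of the $n$-th Ackermann function (Theorem \ref{ack}).

The proof of Theorem \ref{rond} applies an effective form of Greenberg's theorem to a system in about $ms$ unknowns, and this causes the double exponential. We lift the approximate solution to the cone over a resolution of singularities instead. The only obstacle to Newton's method there is an approximate common factor of the homogeneous coordinates. A pigeonhole argument finds this factor, and homogeneity allows us to remove it.

\section{Notations}

Throughout, $\kk$ has characteristic zero and $\K_n$ is the fraction field of $A_n$. We write $A:=\kk[[x,y]]$ and $\K$ for its fraction field. The $\m$-adic valuation is denoted by $\ord$. The order of a vector or of an ideal is the least order of its members, $\|\cdot\|:=\exp(-\ord(\cdot))$, and $d(\cdot,\cdot)$ is the associated distance. The Artin function depends only on the ideal $I=(f)$, and we also denote it by $\beta_I$.

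We write $\varphi^{(h)}$ for the $h$-th iterate of a function $\varphi$. The Ackermann functions are
$$E_1(t):=2t,\qquad E_{n+1}(t):=E_n^{(t)}(1).$$
Thus $E_2(t)=2^t$, and $E_3(t)$ is a tower of height $t$. For a real number $a$ we set $a_+:=\max(a,0)$.

Elkik's ideal $H_f$ \cite{El} is generated by the products $\delta'\delta''$, where $\delta'$ is a minor of size $|f'|$ of the Jacobian matrix of a subfamily $f'$ of $f$, and $\delta''\in((f'):(f))$. In $V(f)$ it defines the locus of points that are not smooth over the coefficient ring.

\section{Jacobian matrix and regular locus}

Let $B:=A[w_1,\dots,w_l]$, let $G$ be a column vector generating an ideal $\PP$ of $B$, and let $DG$ be its Jacobian matrix with respect to \emph{all} the variables $x,y,w$. We adapt the implicit function theorems of Tougeron \cite{To} and Elkik \cite{El} to the regular locus of $B/\PP$. To do so we let $x$ and $y$ vary, as is usual in finite determinacy arguments (compare \cite[Example 4.11]{Ro13}).

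\begin{lemma}\label{split}
Let $u=(u_0,\dots,u_r)$ be elements of $B$ such that $\Spec B/\PP$ is regular outside $V(u)$. For every large enough integer $\nu\geq1$ the following holds:
\begin{equation}\label{N}
\forall b\in(u)^\nu\ \text{ there is a matrix $M_b$ over $B$ with }\ bG\equiv DG\cdot M_b\cdot G \bmod \PP^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\p$ be a prime of $B$ and $\p_0:=\p\cap A$. The ideal $\p_0$ is zero, or principal, or $(x,y)$. The gradients of its generators are linearly independent modulo $\p$, because a nonzero nonunit of $A$ has a partial derivative of smaller order. Their $w$-components are zero. The ring $B_\p/\p_0B_\p$ is a localization of a polynomial ring in $w$ over a field of characteristic zero, so its maximal ideal has generators whose $w$-gradients are independent modulo $\p$. Hence the gradient map $\p B_\p/\p^2B_\p\to\kappa(\p)^{l+2}$ is injective.

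If $\p\supset\PP$ and $\p\notin V(u)$, then $\PP B_\p$ is generated by part of a regular system of parameters. So the gradient map $D:\PP/\PP^2\to(B/\PP)^{l+2}$ is split injective at $\p$. The elements $b\in B$ such that multiplication by $b$ on $\PP/\PP^2$ factors through $D$ form an ideal containing $\PP$. We have just seen that its zero set lies in $V(u)$, so it contains a power of $(u)$. If $\tau\circ D=b\cdot\mathrm{id}$, we define $M_b$ by writing $\tau(e_i)=\sum_j(M_b)_{ij}G_j$, where $(e_i)$ is the standard basis.
\end{proof}

Let $(S,\n)$ be a quotient of $A$. An \emph{$S$-point} is an element $p$ of $\n\times\n\times S^l$. Elements of $B$ can be evaluated at such a point.

\begin{lemma}\label{newton}
Assume \eqref{N}. Let $p$ be an $S$-point and let $\delta\in(u(p))$ be a nonzerodivisor of $S$. If $G(p)\in\delta^{2\nu}\n^c$ with $c\geq1$, then there is an $S$-point $p'\equiv p \bmod \delta^\nu\n^c$ with $G(p')=0$.
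\end{lemma}

\begin{proof}
Since $\delta^\nu\in(u(p))^\nu$, condition \eqref{N} gives $\delta^\nu G(p)=DG(p)v+v'$ with $v\in\delta^{2\nu}\n^c$ and $v'\in\delta^{4\nu}\n^{2c}$. Write $v=-\delta^\nu\varepsilon$ with $\varepsilon\in\delta^\nu\n^c$. Cancelling $\delta^\nu$, we get $G(p)+DG(p)\varepsilon\in\delta^{3\nu}\n^{2c}$. By Taylor's formula $G(p+\varepsilon)\in\delta^{2\nu}\n^{2c}$. Moreover $\delta\in(u(p+\varepsilon))+\delta\n$, so $\delta\in(u(p+\varepsilon))$. We may therefore repeat the construction with $2c$ in place of $c$. The resulting sequence converges to the required point.
\end{proof}

\section{\L ojasiewicz inequality with a singly exponential exponent}

We use resolution of singularities in the following form. It is \cite[Theorem 1.2.1]{Te}, which extends \cite{Hir}, together with the fact that a composition of blow-ups is a blow-up \cite[Tag 080B]{St}.

\begin{theorem}\label{res}
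Let $X$ be a reduced Noetherian excellent scheme over $\Q$. There is a closed subscheme, supported in the singular locus of $X$, whose blow-up is regular.
\end{theorem}

Here is the main theorem.

\begin{theorem}\label{main}
Let $I=(f)$ and $H$ be ideals of $A[z]$ such that $\Spec A[z]/\sqrt I$ is regular outside $V(H)$. There is a constant $C$ such that, for all $s,c\in\N$, every $\ovl z\in A^m$ with
$$\ord H(\ovl z)\leq s\quad\text{and}\quad\ord f(\ovl z)\geq C^{s+1}(c+1)$$
is congruent modulo $\m^c$ to a zero of $f$. In particular, if $f^{-1}(0)\neq\emptyset$, then
\begin{equation}\label{loj}
\|f(\ovl z)\|\geq\Big(\exp(-2)\,d(\ovl z,f^{-1}(0))\Big)^{C\,\|H(\ovl z)\|^{-\log C}}\qquad\forall\,\ovl z\in A^m\setminus H^{-1}(0).
\end{equation}
If $f$ consists of polynomials of $\kk[x,y,z]$ of degree at most $d$ and $H=H_f$, then $C$ may be chosen to depend only on $m$ and $d$.
\end{theorem}

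\begin{rmk}
A scheme that is smooth over $A$ is regular. So the hypothesis holds for $H_f$, and for every $H$ with $\sqrt{H+I}=\sqrt{H_f+I}$. The exponent in \eqref{loj} is polynomial in $1/\|H(\ovl z)\|$, whereas the exponent in \cite{Ro13} is exponential in a power of this quantity.
\end{rmk}

\begin{rmk}
In contrast with Theorem \ref{rond}, we obtain no explicit formula for $C$ in terms of $m$ and $d$. We also leave positive characteristic open. Theorem \ref{rond} is stated in \cite{Ro13} for infinite fields, but the estimate of \cite{Ro10} on which it rests is proved in characteristic zero.
\end{rmk}

The following lemma produces the approximate common factor.

\begin{lemma}\label{gcd}
Let $u$ be a vector with entries in $\kk[[\xi,\eta]]$ such that $\ord u(0,\eta)\leq\sigma$, and let $\kappa,c\geq1$ be integers. There are $a\in\N$, a series $\theta\notin(\xi)$ and a vector $u^*$ such that, with $M:=\kappa a+c$,
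$$M\leq(\kappa+1)^\sigma c,\qquad u\equiv\theta u^*\bmod\xi^M,\qquad \xi^a\in(u^*).$$
\end{lemma}

\begin{proof}
Let $(\eta^{\sigma_j})$ be the image in $\kk[[\eta]]$ of the ideal $((u):\xi^j)$. Then $\sigma\geq\sigma_0\geq\sigma_1\geq\dots\geq0$. Set $a_0:=0$ and $a_{i+1}:=a_i+(\kappa a_i+c)$, so that $\kappa a_i+c=(\kappa+1)^ic$. There is $i\leq\sigma$ with $\sigma_{a_i}=\sigma_{a_{i+1}}$, and we take $a:=a_i$. Thus $\sigma_{a+j}=\sigma_a$ for $0\leq j\leq M$. Choose $\theta\in((u):\xi^a)$ with $\ord\theta(0,\eta)=\sigma_a$.

We claim that $(u)\subset(\theta,\xi^j)$ for $0\leq j\leq M$. Suppose that $b\in(u)$ is written $b=q\theta+\xi^jb'$ with $j<M$. Then $\xi^{a+j}b'\in(u)$, so $\eta^{\sigma_a}$ divides $b'(0,\eta)$. Hence $b'\in(\theta,\xi)$, and the claim follows by induction.

We can therefore write $u\equiv\theta u^*\bmod\xi^M$. Since $\xi^a\theta\in(u)$ and $\theta$ is a nonzerodivisor modulo $\xi^M$, we get $\xi^a\in(u^*)+(\xi^M)$. As $M>a$, this gives $\xi^a\in(u^*)$.
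\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the cone.} Let $X:=\Spec A[z]/\sqrt I$. Choose $g=(g_0,\dots,g_r)$ in $A[z]$ generating on $X$ the ideal $J$ given by Theorem \ref{res}. Write the Rees algebra $\bigoplus_jJ^j$ as $A[z,u]/(G)$, where the new variable $u_i$ is sent to $g_i$ in degree one and the $G_j$ are homogeneous in $u$. Outside $V(u)$ its spectrum is locally the product of the blow-up with $\mathbb G_m$, so it is regular there. For a large enough $\nu$ we thus have, using Lemma \ref{split},
\begin{equation}\label{data}
G_j(z,g(z))^\nu\in I\ \ \forall j,\qquad I\subset(G),\qquad H^\nu\subset(g)+I,\qquad\text{and \eqref{N}}.
\end{equation}
Only \eqref{data} and the homogeneity of $G$ will be used below.

Let $c\geq2$, and set $N_1:=(2\nu+1)^{\nu s}c$ and $N:=N_1+2\nu^2s$. We shall find the required zero when $\ord H(\ovl z)\leq s$ and $\ord f(\ovl z)\geq\nu N$. This proves the first assertion with $C:=(2\nu+1)^\nu$, since $2\nu^2s\leq C^s$ and $\nu(\max(c,2)+1)\leq C(c+1)$ for all $c\in\N$.

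By \eqref{data}, the $A$-point $p:=(x,y,\ovl z,g(\ovl z))$ satisfies $G(p)\in\m^N$, and some $\delta:=g_i(\ovl z)$ has order $\sigma\leq\nu s$. Choose linear coordinates $\xi,\eta$ of $A$ in which $\ord\delta(0,\eta)=\sigma$.

\emph{Step 2: a solution modulo $\xi^{N_1}$.} For $j>2\nu\sigma$, reduction modulo $\xi$ shows that
$$\m^j\subset\delta^{2\nu}\m^{j-2\nu\sigma}+\xi\m^{j-1}.$$
Using this $N_1$ times, we get $\m^N\subset\delta^{2\nu}\m^c+(\xi^{N_1})$. We apply Lemma \ref{newton} in $A/(\xi^{N_1})$ and lift the result to $A$. This gives an $A$-point $p'=(x',y',z',u')$ such that
$$p'\equiv p\bmod\delta\m^c,\qquad G(p')\in(\xi^{N_1}).$$
In particular $u'_i$ is a unit multiple of $\delta$.

\emph{Step 3: removal of the common factor.} Apply Lemma \ref{gcd} to $u'$ with $\kappa=2\nu$. We get $u'\equiv\theta u^*\bmod\xi^M$ and $\xi^a\in(u^*)$, where $M=2\nu a+c\leq N_1$. Since $G$ is homogeneous in $u$ and $\theta$ is a nonzerodivisor modulo $\xi^M$,
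$$G(x',y',z',u^*)\in(\xi^M)\subset(\xi^a)^{2\nu}\m^c.$$
Apply Lemma \ref{newton} in $A$, with $\xi^a$ in place of $\delta$. As $I\subset(G)$, we obtain $(x'',y'',z'')\equiv(x,y,\ovl z)\bmod\m^c$ with $f(x'',y'',z'')=0$. Since $c\geq2$, the substitution $(x,y)\mapsto(x'',y'')$ is an automorphism $\varphi$ of $A$, and it induces the identity modulo $\m^c$. So $\wdt z:=\varphi^{-1}(z'')$ is a zero of $f$ congruent to $\ovl z$ modulo $\m^c$.

If $d(\ovl z,f^{-1}(0))=\exp(-c)$ and $\ord H(\ovl z)=s$, it follows that $\ord f(\ovl z)<C^{s+1}(c+2)$. This gives \eqref{loj}.

\emph{Step 4: uniformity.} For polynomial $f$, the ideal $H_f$ is generated by polynomials of degree bounded in terms of $m$ and $d$ (\cite{Se}, see \cite[Lemma 3.4]{Ro13}). Let $T$ be the affine space over $\Q$ parametrizing pairs $(f,H)$ of systems with these degree bounds; the number of generators can be bounded by linear algebra. The points of $T$ for which $V(f)\setminus V(H)$ is smooth over the residue field form a constructible set $T'$, which contains all the pairs that concern us.

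For $t\in T'$, carry out Step 1 over $\kappa(t)[x,y]$, where Lemma \ref{split} holds by the usual Jacobian criterion. Then \eqref{data} amounts to finitely many polynomial identities with coefficients in $\kappa(t)$. They specialize, with the same $\nu$, to all points of a dense open subset of $\ovl{\{t\}}$, and they persist under field extension. Finitely many such subsets cover $T'$, so $\nu$ is bounded in terms of $m$ and $d$.
\end{proof}

\begin{definition}
For an ideal $I$ of $A[z]$, let $X_0:=(\Spec\K[z]/I\K[z])_{\rm red}$, and let $X_{i+1}$ be the singular locus of $X_i$ with its reduced structure. The \emph{singular depth} of $I$ is the least $h$ such that $X_h$ is regular. It is at most $m$.
\end{definition}

\begin{corollary}\label{tower}
If $I\subset A[z]$ has singular depth $h$, there is a constant $C$ such that
$$\beta_I(c)\leq E_2^{(h)}(Cc)\qquad\forall c\geq1.$$
In particular $\beta_I(c)\leq2^{Cc}$ if $X_0$ has only isolated singularities, for instance if $H_f$ contains a power of $(z)$.
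\end{corollary}

\begin{proof}
Let $I_i\subset A[z]$ be the contraction of the ideal of $X_i$, so that $I\subset I_0\subset\dots\subset I_{h+1}=A[z]$. Clearing denominators, we find $0\neq g\in A$ and $e\geq1$ such that $gI_0^e\subset I$ and each $\Spec A[z]/I_i$ is regular outside $V(gI_{i+1})$. The first condition gives $\beta_I\leq e\beta_{I_0}+\ord g$.

If $\ord I_{i+1}(\ovl z)\geq\beta_{I_{i+1}}(c)$, then $\ovl z$ is congruent modulo $\m^c$ to a zero of $I_{i+1}$, hence of $I_i$. Otherwise we apply Theorem \ref{main} to $I_i$ with $H=gI_{i+1}$. Therefore, for some constant $C_1$,
$$\beta_{I_i}(c)\leq C_1^{\,\beta_{I_{i+1}}(c)+\ord g+1}(c+1),\qquad\beta_{I_{h+1}}=1.$$
We conclude by descending induction on $i$, using $\lambda E_2^{(j)}(t)\leq E_2^{(j)}(\lambda t)$ for positive integers $\lambda$ and $t$.
\end{proof}

\section{Optimality}

\begin{theorem}\label{sharp}
The following hold over $A=\kk[[x,y]]$.
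\begin{enumerate}
\item[(i)] There is a polynomial $f$ in five unknowns with the following property. Let $t\geq1$ and $\alpha,\lambda>0$. If $\|f(\ovl z)\|\geq\lambda\,d(\ovl z,f^{-1}(0))^\alpha$ for all $\ovl z$ with $\ord H_f(\ovl z)\leq6t+1$, then $\alpha\geq2^t$.
\item[(ii)] For every $h\geq1$ there is $f_h\in\mathbb Z[x,y,z_1,\dots,z_{5h-1}]$, of singular depth $h$, such that $\beta_{f_h}(8t+1)>E_2^{(h)}(t)$ for all $t\geq3$.
\item[(iii)] There are $\lambda>1$ and a smooth projective variety over $\kk$ whose homogeneous ideal $I\subset\kk[z]$ satisfies $\beta_I(c)\geq\lambda^c$ for all large $c$.
\end{enumerate}
\end{theorem}

\begin{rmk}
Parts (i) and (ii) show that Theorem \ref{main} and Corollary \ref{tower} are optimal up to the value of $C$. Part (iii) shows that the exponential bound remains optimal for isolated singularities with constant coefficients.
\end{rmk}

We control the parity of a valuation with the anisotropic form $U^2-xV^2$, a classical device in the theory of Diophantine definitions. The approximate solutions come from the next lemma. Let $A_0$ be $\kk$ or a formal power series ring over $\kk$, and let $R:=A_0[[x]]$. For real $L>0$, consider the valuation
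$$v_L\Big(\sum G_{ij}x^iy^j\Big):=\min\{i+Lj\ :\ G_{ij}\neq0\},\qquad G_{ij}\in A_0.$$

\begin{lemma}\label{norm}
Let $\Pi=\prod_j(y^2-x^{a_j})^{e_j}$, where the $a_j>1$ are distinct odd integers. Let $G\in R[y]$ satisfy $v_L(G-\Pi)>v_L(\Pi)$ for all $L>0$. Then $G=U^2-xV^2$ with $U\in R[[y]]$ and $V\in xR[[y]]$.
\end{lemma}

\begin{proof}
Put $x=\xi^2$, and let $\iota$ be the involution $\xi\mapsto-\xi$. Fix $j$ and substitute $y=\xi^{a_j}(1+\tau)$ in $G$. By the hypothesis for $L=a_j/2$, the result is a power of $\xi$ times a polynomial that is congruent modulo $\xi$ to
$$\pm(1+\tau)^b(2+\tau)^{e_j}\tau^{e_j}$$
for some $b\in\N$. By Weierstrass preparation this polynomial has a monic factor congruent to $\tau^{e_j}$ modulo $\xi$. Returning to $y$, we get a monic factor $g_j\in A_0[[\xi]][y]$ of $G$ with $g_j\equiv y^{e_j}\bmod\xi^{a_j}$.

Extend the $\xi$-adic valuation to an algebraic closure. The roots of $g_j$ have the form $\xi^{a_j}(1+\tau)$ with $\tau$ of positive valuation. Since $a_j$ is odd, those of $\iota g_j$ have the form $-\xi^{a_j}(1+\tau)$. Thus all the $g_j$ and $\iota g_j$ are pairwise coprime over the fraction field. With $g:=\prod g_j$ we obtain $G=\varepsilon\, g\,\iota g$, where $\varepsilon\in R[y]$.

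The hypothesis for small $L$ shows that $G\equiv y^{\deg\Pi}\bmod(x,y^{\deg\Pi+1})$. So $\varepsilon\in1+(x,y)$, and $\varepsilon$ is a square in $R[[y]]$. It remains to write $\sqrt\varepsilon\,g=U+\xi V$.
\end{proof}

We shall also use the following fact. If $p$ and $q$ are each a product of $t$ binomials $y^2\pm x^a$, $a\geq1$, and have no binomial in common, then
\begin{equation}\label{power}
y^{2t^2}\in(p,q).
\end{equation}
Indeed, the ideal generated by two distinct binomials contains $y^2$, and $(\prod p_i,\prod q_j)\supset\prod_{i,j}(p_i,q_j)$.

Set
$$F(x,y;P,Q,U,V):=(P^2+yQ^2)(x^4P^4+yQ^4)-y(U^2-xV^2).$$

\begin{lemma}\label{F}
The only zero of $F$ in $\K^4$ is the origin. For every $t\geq1$ there are $\ovl P_t,\ovl Q_t,\ovl U_t,\ovl V_t\in A$ such that
$$F(\ovl P_t,\ovl Q_t,\ovl U_t,\ovl V_t)\in(x^{2^t}),\qquad y^{2t^2}\in(\ovl P_t,\ovl Q_t),$$
$$(\ovl P_t,\ovl Q_t,\ovl U_t,\ovl V_t)\equiv\big(y^{2t},\,y^{2t},\,y^{6t}\sqrt{1+y},\,0\big)\bmod x.$$
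\end{lemma}

\begin{proof}
Let $v$ be the $y$-adic valuation, and suppose that $(P,Q)\neq(0,0)$. The factors $P^2+yQ^2$ and $x^4P^4+yQ^4$ both have even valuation if $v(P)\leq v(Q)$, and both have odd valuation otherwise. So their product has even valuation. Since $x$ is not a square in the residue field $\kk((x))$, the valuation of $y(U^2-xV^2)$ is odd unless $U=V=0$. This proves the first assertion.

Set $a_j:=8\cdot2^j-7$ and $b_j:=7\cdot2^j-7$. These integers are odd and $1<b_1<a_1<b_2<a_2<\cdots$. Let
$$P=\ovl P_t:=\prod_{j=1}^t(y^2-x^{a_j}),\qquad Q=\ovl Q_t:=\prod_{j=1}^t(y^2-x^{b_j}).$$
The function $\rho(L):=v_L(P)-v_L(Q)$ vanishes near $0$. It has slope $2$ on the intervals $[b_j/2,a_j/2]$, $j\leq t$, and slope $0$ elsewhere. Its values at their endpoints are $\rho(b_j/2)=2^j-2$ and $\rho(a_j/2)=2^{j+1}-2$. Checking at these points, we find
$$2\rho(L)<L\quad\text{for }L>0,\qquad\quad L<4\rho(L)+4\quad\text{for }0<L\leq b_t/2.$$

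By the first inequality, Lemma \ref{norm} applies to $G_1:=P^2+yQ^2$ with $\Pi=P^2$. Consider the polynomial $Z:=x^4(P^4-P(x,0)^4)/y$. The second inequality gives $v_L(Z)>v_L(Q^4)$ for $L\leq b_t/2$. This remains true for larger $L$, where $v_L(Q)$ is constant and $v_L(Z)$ is nondecreasing. So Lemma \ref{norm} also applies to $G_2:=Q^4+Z$ with $\Pi=Q^4$.

By multiplicativity of the norm, $G_1G_2=\ovl U_t^2-x\ovl V_t^2$ with $\ovl V_t\in(x)$. The value of $F$ is then $x^4P(x,0)^4G_1$, which lies in $(x^{2^t})$. Since $G_1G_2\equiv y^{12t}(1+y)\bmod x$, the congruence holds for a suitable sign of $\ovl U_t$. The remaining assertion is \eqref{power}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $f:=F(T,y;P,Q,U,V)$, where $T$ is a fifth unknown. For odd $c>2t$, let $\ovl z$ be obtained from $(x,\ovl P_t,\ovl Q_t,\ovl U_t,\ovl V_t)$ by substituting $x^c$ for $x$. Then $\ord f(\ovl z)\geq2^tc$. Moreover $\ord H_f(\ovl z)\leq6t+1$, because $\partial f/\partial U=-2yU$.

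At a zero of $f$ congruent to $\ovl z$ modulo $\m^{c+1}$, the series $T(x,0)$ would have odd order $c$, so it would be a nonsquare in $\kk((x))$. The parity argument of Lemma \ref{F} would give $P=0$, which contradicts $c>2t$. Hence $d(\ovl z,f^{-1}(0))\geq\exp(-c)$. Letting $c\to\infty$, we get $\alpha\geq2^t$.

\smallskip
(ii) Let $F_i:=F$ for odd $i$, and let $F_i$ be $F$ with $x$ and $y$ exchanged for even $i$. Put $f_1:=F(P_1,Q_1,U_1,V_1)$. For $i\geq2$, take new unknowns $P_i,Q_i,U_i,\lambda_i,\mu_i$ and set
$$V_i:=f_{i-1}+\lambda_iP_i+\mu_iQ_i,\qquad f_i:=F_i(P_i,Q_i,U_i,V_i).$$

We first compute the depth. Let $i\geq2$, and consider a point over an algebraic closure of $\K$ where $f_i$ and its partial derivatives vanish. Differentiating in $U_i,\lambda_i,\mu_i$ gives $U_i=V_iP_i=V_iQ_i=0$. Together with $f_i=0$ this forces $V_i=0$. The binary sextic in $F_i$ is squarefree, so the derivatives in $P_i,Q_i$ then give $P_i=Q_i=0$. Conversely all such points are singular. The singular locus of $\{f_i=0\}$ is therefore
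$$\{P_i=Q_i=U_i=f_{i-1}=0\}\simeq\{f_{i-1}=0\}\times\mathbb A^2.$$
In the same way $\{f_1=0\}$ is singular exactly at the origin. In particular these hypersurfaces are reduced, and $f_h$ has singular depth $h$.

By Lemma \ref{F} and descending induction, every zero of $f_h$ over $A$ has $P_1=0$. Set $t_i:=4E_2^{(i-1)}(t)$. As $t\geq3$, we have $4t_i^2\leq2^{t_{i-1}}$. We choose values of the unknowns successively, so that $f_i\in(x^{2^{t_i}})$ for odd $i$ and $f_i\in(y^{2^{t_i}})$ for even $i$. For $i=1$ we use Lemma \ref{F}, and then $\ord P_1\leq8t$. For odd $i>1$, let $g:=y^{2t_i^2}$ and take
$$(P_i,Q_i,U_i):=(g\ovl P_{t_i},\,g\ovl Q_{t_i},\,g^3\ovl U_{t_i}).$$
Since $f_{i-1}\in(g^2)\subset(P_i,Q_i)$, we can choose $\lambda_i,\mu_i\in A$ so that $V_i=g^3\ovl V_{t_i}$. Then $f_i\in(x^{2^{t_i}})$ by weighted homogeneity. The case of even $i$ is symmetric. In the end $\ord f_h\geq2^{t_h}\geq E_2^{(h)}(t)$, which proves (ii).

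\smallskip
(iii) Let $\Gamma$ be the elliptic curve with affine equation $w=\xi^3+w^3$, and let $w(\xi)\in\xi\kk[[\xi]]$ be its branch at the origin. Define $W\subset\mathbb A^7_\kk$ by
$$w_1=\xi_1^3+w_1^3,\qquad w_2=\xi_2^3+w_2^3,\qquad F(\xi_1,\xi_2;P,1,U,V)=0.$$
The vector
$$\ovl q:=\big(x,\,w(x),\,y,\,w(y),\,\ovl P_t/\ovl Q_t,\,\ovl U_t/\ovl Q_t^3,\,\ovl V_t/\ovl Q_t^3\big)$$
defines a point of $W$ with values in the local ring $A_{(x)}/(x^{2^t})$. Its reduction $\gamma\in W(\kk((y)))$ does not depend on $t$, and $W$ is smooth at $\gamma$ since $\partial F/\partial U\neq0$ there.

By \cite{Hir}, a neighbourhood of $\gamma$ in $W$ is an open subset of a smooth projective variety $Y\subset\mathbb P^r_\kk$. Let $I$ be the homogeneous ideal of $Y$. Near $\gamma$ the embedding is given by a vector $\phi$ of polynomials with $\phi(\gamma)\neq0$. Choose forms $\psi_0,\dots,\psi_7$ of the same degree such that $\psi_0(\phi(\gamma))\neq0$, the set $Y\setminus V(\psi_0)$ lies in this neighbourhood, and the $\psi_i/\psi_0$ are the coordinates of $W$ on that set.

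For a fixed large $e$, the vector $\ovl z:=\ovl Q_t^{\,e}\phi(\ovl q)$ has entries in $A$. It satisfies
$$I(\ovl z)\subset x^{2^t}A,\qquad\psi_i(\ovl z)\equiv\ovl q_i\,\psi_0(\ovl z)\bmod x^{2^t}A\quad(1\leq i\leq4).$$
Reducing modulo $x$, we see that $\sigma:=\ord\psi_0(\ovl z)$ is $O(t)$. Take $t$ so large that $\sigma+2\leq2^t$. It suffices to show that no zero of $I$ is congruent to $\ovl z$ modulo $\m^{\sigma+2}$.

Such a zero would give a point $q\in W(\K)$ with $\ord(q_i-\ovl q_i)\geq2$ for $i\leq4$. Every $\K$-point of $\Gamma$ extends to $\Spec A$: its indeterminacy is resolved by point blow-ups, and the exceptional curves, being rational, map to points of $\Gamma$. Since $q_1,\dots,q_4$ have positive order, the extensions of $(q_1,q_2)$ and $(q_3,q_4)$ send the closed point to the origin. So $q_1,q_3\in A$, and they are congruent to $x,y$ modulo $\m^2$. Thus $A=\kk[[q_1,q_3]]$, and $F(q_1,q_3;q_5,1,q_6,q_7)=0$ contradicts Lemma \ref{F}.
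\end{proof}

\section{Power series in more variables}

\begin{theorem}\label{ack}
Let $n\geq2$, and consider Artin functions over $A_n$ of systems in $\kk[x_1,\dots,x_n,z]$.
\begin{enumerate}
\item[(i)] For every system $f$ there is $h$ such that $\beta_f(c)\leq E_n^{(h)}(c)$ for all $c\geq1$.
\item[(ii)] For every $h$ there is a system $f$ such that $\beta_f(c)\geq E_n^{(h)}(c)$ for all large $c$.
\end{enumerate}
\end{theorem}

\begin{rmk}
Part (i) only keeps track of the bounds in Artin's induction \cite{Ar69}, in the spirit of \cite{La} and \cite{Ro13}. The new assertion is (ii). It shows that in three variables a single system can have an Artin function exceeding a tower of height $c$.
\end{rmk}

\begin{proof}[Proof of (ii)]
Say that a function $\varphi:\N\to\N$ tending to infinity is \emph{attainable from $x_i$ to $x_j$} over $A_n$ if there is a system $f(w)$, $w=(w_0,w_1,\dots)$, with polynomial coefficients and the following two properties:
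\begin{itemize}
\item every zero of $f$ over $\K_n$ has $w_0=0$;
\item for all large $N$ there is $\ovl w$ over $A_n$ with $\ovl w_0=x_i^N$ and $f(\ovl w)\in(x_j^{\varphi(N)})$.
\end{itemize}
In this case $\beta_f(N+1)>\varphi(N)$. If moreover $f'(w')$ attains $\varphi'$ from $x_j$ to $x_l$, then the system $f(w)=w'_0\lambda$, $f'(w')=0$, where $\lambda$ is a vector of new unknowns, attains $\varphi'\circ\varphi$ from $x_i$ to $x_l$.

We prove by induction on $n$ that $\varphi_n(N):=E_n(\lfloor\sqrt{N/2}\rfloor)$ is attainable from $x_n$ to $x_1$ over $A_n$. Since $\varphi_n^{(2)}(N)\geq E_n(N)$ for large $N$, symmetry and composition then show that every iterate of $E_n$ is attainable from $x_1$ to $x_1$, which gives (ii). For $n=2$ we use the system $F=0$, $w_0=\lambda P+\mu Q$, and Lemma \ref{F}.

Assume the assertion for $n$, and write $x:=x_1$, $y:=x_{n+1}$. Take a system attaining $E_n^{(2)}$ from $x$ to $x$ over $A_n$, and add an equation $w_0w'=1$. Homogenize all the equations to a common degree $d$ with a new variable $W_0$. We obtain forms $\Phi_l(W)$ having no common zero over $\K_n$ with $W_0\neq0$. For all $N\geq N_1$, where $N_1$ is a large constant, there is a vector $\omega(N)$ with entries in $x^{-N}A_n$ and $W_0$-coordinate $1$ such that
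$$\Phi_l(\omega(N))\in x^{dE_n(N)}A_n\qquad\forall l.$$
Set $N_{j+1}:=E_n(N_j)$, $a_j:=4dN_j+1$ and $\omega_j:=\omega(N_j)$ for $j\geq1$. We take $N_1$ so large that $a_{j+1}\geq4a_j$. Set also $N_0:=0$ and $\omega_0:=(1,0,\dots,0)$.

The new system involves two copies $W^0,W^1$ of $W$. With $\Delta:=W^0_0+W^1_0$, its equations are, for $i=0,1$ and all relevant $l$,
\begin{align}
\Delta^2+y(W^i_l)^2&=U^2-xV^2,\label{e1}\\
y\Delta^{2d}+x^{a_1}\Phi_l(W^i)^2&=y(U^2-xV^2),\label{e2}\\
w_0&=\lambda W^0_0+\mu W^1_0.\label{e3}
\end{align}
Here $w_0,\lambda,\mu$ are new unknowns, and each equation in \eqref{e1} and \eqref{e2} has its own pair of unknowns $U,V$.

Consider a solution over $\K_{n+1}\subset\K_n((y))$, and let $v$ be the $y$-adic valuation. By parity, \eqref{e1} gives $v(W^i_l)\geq v(\Delta)$. If $\Delta\neq0$, then \eqref{e2} gives $v(\Phi_l(W^i))>d\,v(\Delta)$. The residues of $W^0/\Delta$ and $W^1/\Delta$ would then be zeros of $\Phi$ over $\K_n$ whose $W_0$-coordinates add up to $1$, which is impossible. So $\Delta=0$, whence $W^0=W^1=0$ and $w_0=0$.

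We now construct approximate solutions. For $t\geq1$ write
$$\Pi:=\prod_{j=1}^t(y^2-x^{a_j})=\sum_{j=0}^tm_j,$$
where $m_j$ is $x^{a_1+\dots+a_j}y^{2(t-j)}$ times a unit of $\kk[[x]]$. For $L>0$ we have
$$\varepsilon_j:=v_L(m_j)-v_L(\Pi)=\sum_{i\leq j}(a_i-2L)_++\sum_{j<i\leq t}(2L-a_i)_+.$$
Put $\ovl W^i:=\sum_{j\equiv i\ (2)}m_j\omega_j$. These vectors have entries in $A_n[y]$, and they give $\Delta=\Pi$.

We have $L+2\varepsilon_j>2N_j$ for all $j$. This is clear for $j=0$, and for $j\geq1$ the left side is at least $a_j/2$. Hence $v_L(y(\ovl W^i_l)^2)>v_L(\Pi^2)$, and Lemma \ref{norm} solves \eqref{e1} exactly.

Expand $\Phi_l(\ovl W^i)$ as a form in the $m_j$. Write it as $\Psi+\Theta$, where $\Theta:=m_t^d\Phi_l(\omega_t)$ if $t\equiv i\bmod2$ and $\Theta:=0$ otherwise. Then $\Psi\in yA_n[y]$. For a term $\tau$ of $\Psi$, put $e(\tau):=v_L(\tau)-d\,v_L(\Pi)$. We claim that
$$a_1+2e(\tau)>L.$$
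Suppose first that $\tau=m_j^d\Phi_l(\omega_j)$ with $j<t$. Then the claim follows from
$$2\varepsilon_j\geq L-a_{j+1}/2\qquad\text{and}\qquad a_1+2v_L(\Phi_l(\omega_j))>a_{j+1}/2.$$
Otherwise the smallest and largest indices $j,j'$ occurring in $\tau$ satisfy $j'\geq j+2$. With $M:=\max(2L,a_{j'})$ we get
$$e(\tau)\geq\varepsilon_j+\varepsilon_{j'}-dN_{j'}\geq M-a_{j+1}-dN_{j'}\geq M/2\geq L.$$
This proves the claim. By Lemma \ref{norm}, $\Pi^{2d}+x^{a_1}\Psi^2/y=U^2-xV^2$ for some $U,V\in A_{n+1}$. The error in \eqref{e2} is then $x^{a_1}(2\Psi+\Theta)\Theta$. It is divisible by $x^{N_{t+1}}$, and $N_{t+1}=E_n^{(t)}(N_1)\geq E_{n+1}(t)$.

Finally $\ovl W^0_0\pm\ovl W^1_0=\prod_j(y^2\mp x^{a_j})$. By \eqref{power}, we can solve \eqref{e3} with $w_0=y^N$ for any $N\geq2t^2$. So $\varphi_{n+1}$ is attainable from $y$ to $x$.
\end{proof}

\begin{proof}[Proof of (i)]
Say that a function on the positive integers has \emph{level $n$} if it is bounded by an iterate of $E_n$. Let $b_n(M)$ be the supremum of $\beta_I(c)$ over all $m,c\leq M$ and all ideals $I$ of $\kk[x_1,\dots,x_n,z_1,\dots,z_m]$ generated in degree at most $M$. By \cite[Th\'eor\`eme 3.1]{Ro10}, $b_1$ has level $2$. Let $n\geq2$ and assume that $b_{n-1}$ has level $n$. We prove (i) for $n$, and we show that $b_n$ has level $n+1$.

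Let $I$ be a proper ideal as above and write $\sqrt I=(G)$. Let $H$ be Elkik's ideal of $G$ over $\kk$, with respect to all the variables $x,z$. By generic smoothness, $I':=\sqrt I+H$ has smaller dimension than $I$. Standard bounds (\cite{Se}, \cite[\S2]{Ro10}) give an increasing function $\Lambda_0(M)\geq M$ of level $2$ that bounds the degrees of $G$, the degrees of generators $\delta=\delta'\delta''$ of $H$, and an exponent $e$ with $(\sqrt I)^e\subset I$.

Let $s:=\beta_{I'}(c)$, and let $p=(x,\ovl z)$ satisfy $\ord G(p)\geq N\geq 2s+c+2$. If $\ord H(p)\geq s$, then $\ovl z$ is congruent modulo $\m^c$ to a zero of $I'$, hence of $I$. Otherwise $r:=\ord\delta(p)^2<2s$ for some generator $\delta$. In suitable linear coordinates, $\delta(p)^2$ is a unit times a Weierstrass polynomial $a$ of degree and order $r$. Perform the Weierstrass division $p=aq+p^*$.

The coefficients of the remainders of $\delta(p^*)^2$ and $G(p^*)$ modulo $a$ are polynomials of degree at most $2r\Lambda_0(M)$ in the $(m+n+1)r$ coefficients of $a$ and $p^*$. Their values have order at least $N-r$, since taking the remainder by $a$ does not lower the order. Put $c':=c+r+2$ and assume also that
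$$N\geq r+b_{n-1}\big((m+n+1)r+2r\Lambda_0(M)+c'\big).$$
We can then change the coefficients of $a$ and $p^*$ modulo $\m^{c'}$ so that these remainders vanish. Keeping $q$, we obtain $a'\equiv a$ and $p'\equiv p$ modulo $\m^{c'}$ such that $a'$ divides $\delta(p')^2$ and $G(p')$. Both $a'$ and $\delta(p')^2$ have order $r$, so they are associates. Hence $G(p')\in\delta(p')^2\m^{c+2}$.

Let $G'$ be the subfamily of $G$ to which the minor $\delta'$ belongs. Tougeron's theorem \cite{To} says that if $G'(p')\in\delta'(p')^2\m^j$ with $j\geq1$, then $G'$ has a zero congruent to $p'$ modulo $\m^j$. We use it with $j=c+2+2\ord\delta''(p')$. The factor $\delta''$ does not vanish at this zero, so it is a zero of $G$. An automorphism restores the coordinates $x$, as in the proof of Theorem \ref{main}.

We have shown that $\beta_I(c)\leq\Lambda(M+\beta_{I'}(c))$ for a function $\Lambda$ of level $n$ independent of $I$. The ideal $I'$ is generated in degree at most $\Lambda_0(M)$, and after at most $m+n+1$ such steps we reach the unit ideal. Hence
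$$\beta_I(c)\leq E_n^{(h(m+n+1))}(M)$$
for some $h$ independent of $I$ and $M$. This proves (i). It also gives $b_n(M)\leq E_{n+1}(h(M+n+1)+M)$, so $b_n$ has level $n+1$.
\end{proof}

\begin{thebibliography}{Ro18}
\bibitem[Ar69]{Ar69} M. Artin, Algebraic approximation of structures over complete local rings, \emph{Publ. Math. IH\'ES} 36 (1969), 23--58.
\bibitem[Ar70]{Ar70} M. Artin, Construction techniques for algebraic spaces, \emph{Actes du Congr\`es International des Math\'ematiciens} (Nice, 1970), Tome 1, 419--423.
\bibitem[El]{El} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973), 553--603.
\bibitem[Gr]{Gr} M. J. Greenberg, Rational points in Henselian discrete valuation rings, \emph{Publ. Math. IH\'ES} 31 (1966), 59--64.
\bibitem[Hi]{Hi} M. Hickel, Un cas de majoration affine pour la fonction d'approximation d'Artin, \emph{C. R. Math. Acad. Sci. Paris} 346 (2008), 753--756.
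\bibitem[Hir]{Hir} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \emph{Ann. of Math.} 79 (1964), 109--326.
\bibitem[La]{La} D. Lascar, Caract\`ere effectif des th\'eor\`emes d'approximation d'Artin, \emph{C. R. Acad. Sci. Paris} 287 (1978), 907--910.
\bibitem[PP]{PP} G. Pfister, D. Popescu, Die strenge Approximationseigenschaft lokaler Ringe, \emph{Invent. Math.} 30 (1975), 145--174.
\bibitem[Ro05]{Ro05} G. Rond, Sur la lin\'earit\'e de la fonction de Artin, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005), 979--988.
\bibitem[Ro10]{Ro10} G. Rond, Bornes effectives des fonctions d'approximation des solutions formelles d'\'equations binomiales, \emph{J. Algebra} 323 (2010), 2547--2555; arXiv:1301.2418.
\bibitem[Ro13]{Ro13} G. Rond, \L ojasiewicz inequality over the ring of power series in two variables, arXiv:1301.2419.
\bibitem[Ro18]{Ro18} G. Rond, Artin approximation, \emph{J. Singul.} 17 (2018), 108--192.
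\bibitem[Se]{Se} A. Seidenberg, Constructions in algebra, \emph{Trans. Amer. Math. Soc.} 197 (1974), 273--313.
\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[Te]{Te} M. Temkin, Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case, \emph{Duke Math. J.} 161 (2012), 2207--2254.
\bibitem[To]{To} J.-Cl. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\end{thebibliography}

\end{document}
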